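# The optimal exponent in Fujiwara's theorem is quadratic in the genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fujiwara proved that for each surface $S$ there is $M(S)$ such that $\langle a^n,b^m\rangle$ is free and convex cocompact for all independent pseudo-Anosov classes $a,b$ and all $n,m\ge M(S)$. The known acylindricity constants give an exponential bound on $M(S)$. We prove $M(S)\le C\chi(S)^2$ with $C$ absolute, and show that this order is optimal for closed surfaces. The same bound gives freeness for arbitrary independent pure mapping classes, which answers a question of Leininger and Margalit.

## 1. Introduction

Let $S$ be a connected oriented surface of finite type with $\chi(S)<0$, other than the thrice-punctured sphere. Boundary components are treated as punctures. Let $\mathcal C(S)$ be the curve graph, which is the Farey graph for the once-punctured torus and the four-punctured sphere. Write $\ell(a)=\lim d(x,a^nx)/n$ for the stable translation length of $a\in\mathrm{Mod}(S)$ on $\mathcal C(S)$. Two mapping classes are *independent* if no nonzero powers of them commute. An *absolute* constant depends on nothing, not even on $S$.

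### Previous results

Fujiwara [F] proved that there is a constant $M$, depending on $S$, such that for all independent pseudo-Anosov $a,b$ and all $n,m\ge M$, the group $\langle a^n,b^m\rangle$ is free of rank two and convex cocompact. Let $M(S)$ be the least such constant.

His proof rests on Bowditch's acylindricity theorem [Bo]. Webb [W] made that theorem effective by counting curves on tight geodesics. With uniform hyperbolicity of curve graphs [HPW], this gives $M(S)\le e^{O(|\chi(S)|)}$, the best previous bound that I know of. Webb also showed that his count really is exponential. The effective exponents of Runnels [R] depend on the chosen elements.

For arbitrary $a,b$, Koberda [Ko] showed that suitable powers, depending on $a$ and $b$, commute or generate a free group. Mangahas [M1, M2] obtained uniform exponents for many pairs of pure classes, in some cases after replacing one generator by a conjugate of the other. Fujiwara [F] raised the question of a uniform bound for general elements of infinite order. Leininger and Margalit [LM] asked whether there is $N(S)$ such that $\langle a^N,b^N\rangle$ is always abelian or free. This property is called the uniform power alternative in [HMS].

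### New results

**Theorem A.** *There is an absolute constant $C$ such that $M(S)\le C\chi(S)^2$ for every $S$. On the closed surface $S_g$ of genus $g\ge40$, there are independent pseudo-Anosov classes $a,b$ and an integer $n\ge g^2/40$ such that $\langle a^n,b^n\rangle$ contains $\mathbb Z^2$. Hence $M(S_g)\asymp g^2$.*

The upper bound follows from a finer statement. For a pseudo-Anosov $a$, let $\nu(a)$ be the least $\nu\ge1$ such that the pseudo-Anosov homeomorphism $a^\nu$ fixes some point, possibly a puncture, together with every half-leaf of the invariant foliations at that point. Put
$$\kappa(a)=\nu(a)\,|\chi(S)|.$$
We will see that $\kappa(a)\le6\chi(S)^2$. Let $E(a)$ be the stabilizer of the pair of fixed points of $a$ in $\partial\mathcal C(S)$. It contains $\langle a\rangle$ with finite index. An element $b$ of infinite order is independent of $a$ exactly when $\langle b\rangle\cap E(a)=1$.

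**Theorem B.** *There is an absolute constant $C$ with the following property. Let $a$ be pseudo-Anosov, and let $b$ be any mapping class with $\langle b\rangle\cap E(a)=1$. If*
$$|n|\ge C\bigl(\kappa(a)+\ell(b)/\ell(a)\bigr),$$
*then $\langle a^n,b\rangle=\langle a^n\rangle*\langle b\rangle$, and every element of this group not conjugate into $\langle b\rangle$ is pseudo-Anosov. If $b$ is pseudo-Anosov, the group is convex cocompact.*

In the Torelli group of $S_g$, an exponent linear in $g$ therefore suffices. Indeed, a pseudo-Anosov there has negative Lefschetz number, and a fixed point with rotated half-leaves has index $+1$, so $\nu(a)=1$. This use of Lefschetz numbers is as in [BS].

**Theorem C.** *There is an absolute constant $C$ such that for all independent pure mapping classes $a,b$ and all $|n|,|m|\ge C\chi(S)^2$, the group $\langle a^n,b^m\rangle$ is free of rank two. Moreover, there is $N=N(S)$ such that for all $a,b\in\mathrm{Mod}(S)$, the group $\langle a^N,b^N\rangle$ is abelian or free of rank two.*

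The main work is the following replacement for acylindricity. An *axis* of $a$ is a geodesic line $A\subset\mathcal C(S)$ joining its two fixed points. Let $\pi_A$ denote a nearest-point projection to $A$.

**Theorem D.** *There is an absolute constant $C$ such that if $a$ is pseudo-Anosov with axis $A$, and $f\notin E(a)$, then $\operatorname{diam}\pi_A(fA)\le C\kappa(a)\ell(a)$.*

To prove it, we show that if $A$ and $fA$ fellow travel for a large multiple of $\kappa(a)$ periods, then the two veering triangulations agree along a long stretch. Counting tetrahedra then places many elements $a^{-j}(fa^{\pm1}f^{-1})^j$ in a single finite subgroup. Finite subgroups have order linear in $|\chi(S)|$, so two of these elements coincide.

We do not optimize the absolute constants, and we claim sharpness only for closed surfaces.

## 2. Flat structures and veering triangulations

### 2.1. The flat structure

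Fix a pseudo-Anosov $a$ with dilatation $\lambda$. Let $q$ be its half-translation structure, in which $a$ has derivative $\pm\operatorname{diag}(\lambda^{-1},\lambda)$. The set $\Sigma$ of *singularities* consists of all cone points and all punctures. The cone angles are $m\pi$, with $m\ge1$ at punctures and $m\ge3$ at the other singularities. There are no horizontal or vertical saddle connections.

Put $S^\circ=S\setminus\Sigma$, and let $\widetilde S$ be the metric completion of the universal cover of $S^\circ$. This is a CAT(0) space. Its geodesics minimize both total horizontal and total vertical variation.

A *segment* is a piece of a saddle connection, or of a horizontal or vertical leaf, with no singularity in its interior. A segment $u$ has width $w(u)$, height $h(u)$ and *steepness* $s(u)=h(u)/w(u)$. *Rectangles* are immersed, have horizontal and vertical sides, and have no singularity in their interior.

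A *curve* is an essential nonperipheral simple closed curve, up to isotopy. We use the following standard facts (see [DLR, §2], [MT, §2]).

**(F1)** A curve $\gamma$ has a geodesic representative $\gamma^*$ which is a concatenation of saddle connections. Their total width $w(\gamma)$ and total height $h(\gamma)$ are the intersection numbers of $\gamma$ with the vertical and horizontal foliations. We put $s(\gamma)=h(\gamma)/w(\gamma)$.

**(F2)** Given two curves and sufficiently small discs about the singularities, there are simple representatives in minimal position which follow the geodesics. Outside the discs they consist of one strand parallel and close to each saddle connection, counted with multiplicity. They cross a disc once for each passage of the geodesic through its centre.

Segments *cross* if they meet transversely at an interior point. By (F2), the saddle connections of $\gamma^*$ do not cross one another, and $\alpha^*$ and $\beta^*$ cross at most $i(\alpha,\beta)$ times.

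### 2.2. Sections

A *veering edge* is a saddle connection $e$ which is a diagonal of a rectangle $R(e)$. A *section* is a triangulation by veering edges with vertex set $\Sigma$. A maximal rectangle has one singularity in the interior of each side, and these span a quadrilateral. An *upward flip* of a section replaces the left–right diagonal of such a quadrilateral by its bottom–top diagonal. The new edge is narrower and taller than the old one.

We use three facts, due to Agol [A], Guéraud [G, §2] and Minsky–Taylor [MT, §3].

**(V1)** There is an ideal triangulation of $S^\circ\times\mathbb R$ whose edges correspond to the veering edges and whose tetrahedra correspond to the maximal rectangles. Sections correspond to the subcomplexes which are graphs of continuous functions $S^\circ\to\mathbb R$. An upward flip moves a graph up across one tetrahedron.

**(V2)** There are an integer $V\ge1$ and sections $T_v$, $v\in\mathbb Z$, such that $T_{v+1}$ is an upward flip of $T_v$ and $aT_v=T_{v+V}$. Every veering edge lies in some $T_v$.

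**(V3)** Any two sections are joined by finitely many flips, upward or downward. If both contain an edge $e$, the intermediate sections can be chosen to contain $e$.

Define the *level* of a section $T$ to be the signed number of tetrahedra between $T_0$ and $T$. An upward flip raises the level by $1$, and $a$ raises it by $V$.

**Lemma 2.1.** *Two sections of the same level share an edge.*

*Proof.* Otherwise their graphs are disjoint. Since $S^\circ$ is connected, one graph lies strictly above the other, so their levels differ. ∎

The *sign* of a saddle connection is the sign of its Euclidean slope. Up to reflections in the axes, a triangle having sides of both signs has vertices
$$O=(0,0),\quad P=(W,y),\quad Q=(x,H),\qquad 0<x<W,\quad 0<y<H. \tag{1}$$
Such a triangle is covered by the rectangles spanned by its sides. Exactly one of its corners contains a vertical ray, namely the corner opposite the widest side.

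**Lemma 2.2.** *A triangulation by saddle connections is a section if and only if every triangle has sides of both signs.*

*Proof.* If all sides of a triangle have the same sign, then one vertex lies inside the rectangle spanned by the opposite side.

Conversely, suppose that all triangles have the form (1). Take a side $e$ of a triangle $\Delta$, and the half of the rectangle spanned by $e$ on the side of $\Delta$. By inspection of (1), this half-rectangle misses the third vertex. Its part outside $\Delta$ lies in the outer half-rectangle of another side of $\Delta$. By induction on the number of triangles crossed, a horizontal ray starting in the interior of $e$ cannot hit a singularity before leaving the half-rectangle. So $e$ is a veering edge. ∎

A section has $2|\chi(S^\circ)|$ triangles, so this is also the number of vertical half-leaves at singularities. If $z$ singularities are not punctures, then $3z\le2(|\chi(S)|+z)$. Hence $|\chi(S^\circ)|\le3|\chi(S)|$. It follows that
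$$\nu(a)\le6|\chi(S)|,\qquad\text{and every section has }N\le9|\chi(S)|\text{ edges.}$$

### 2.3. Comparing two flat structures

A section $T$ has a dual train track $\tau^+(T)$, with one branch crossing each edge. In each triangle it joins the widest side to the other two sides. It carries the vertical foliation, with the widths of the edges as weights. Using tallest sides and heights gives a track $\tau^-(T)$ carrying the horizontal foliation.

Both tracks are determined by the topological triangulation, the signs of its edges and the orientation of $S$. We use two standard facts [PH]. The measured foliations carried by a track form a closed set. A carried foliation determines its weights uniquely and continuously.

Let $\mathcal X$ be the set of triangulations of $S$ with signed edges, having every puncture as a vertex, up to isotopy of $S$. Vertices which are not punctures may move during an isotopy. The group $\mathrm{Mod}(S)$ acts on $\mathcal X$. Stabilizers are finite, because they are represented by simplicial automorphisms.

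Distinct sections of $q$ give distinct elements of $\mathcal X$. Indeed, an isotopy between two signed sections matches their tracks, so it matches the widths and heights of corresponding edges. It therefore yields an isometry of $q$ isotopic to the identity, and such an isometry is the identity. We regard the sections of $q$ as a subset of $\mathcal X$.

Let $q'$ be the flat structure of a second pseudo-Anosov, with vertical and horizontal measured foliations $\mu^+$ and $\mu^-$. Call a section $T$ of $q$ *good* if $\tau^+(T)$ carries $\mu^+$ and $\tau^-(T)$ carries $\mu^-$, with all weights positive. The next lemma uses the width and height coordinates on veering triangulations; compare [B+].

**Lemma 2.3.** *A good section is, as an element of $\mathcal X$, a section of $q'$. An upward flip between two good sections is also an upward flip for $q'$.*

*Proof.* Rebuild each triangle of $T$, using the weights of $\mu^+$ as widths and those of $\mu^-$ as heights, and keeping the signs. Positivity and the switch conditions say precisely that we get triangles of the form (1). They glue to a half-translation structure. Linear interpolation of the weights shows that the cone angles are unchanged.

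The new structure has vertical and horizontal foliations $\mu^+$ and $\mu^-$. These determine a flat structure up to isotopy [GM], so the new structure is $q'$. By Lemma 2.2, $T$ is a section of $q'$.

Now let $T\to T'$ be an upward flip at $e$ between good sections. The edge $e$ is widest in both adjacent triangles, for $q$ and hence for $q'$. By (1) and Lemma 2.2, it can be flipped upward in $q'$, giving a section $T''$ of $q'$. The elements $T',T''\in\mathcal X$ can differ only in the sign of the new edge. The two signs give the left and right splittings of $\tau^+(T)$ at $e$. Only one of these splittings carries $\mu^+$ with positive weights. So $T'=T''$. ∎

## 3. Estimates in the flat structure

The first lemma is a Perron–Frobenius estimate in the spirit of [MM1] and [GT].

**Lemma 3.1.** *There is an integer $k$ with $60|\chi(S)|\le k\le120\kappa(a)$, the same for all conjugates of $a^{\pm1}$, with the following properties. The number $\Lambda=\lambda^k$ is at least $1024$. After multiplying the horizontal and vertical coordinates by suitable constants:*

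1. *every saddle connection $\sigma$ satisfies $w(\sigma)h(\sigma)\ge1$;*
2. *a horizontal segment of length $W$ meets a vertical segment of length $H$ whenever $WH\ge\Lambda$;*
3. *all edges of $T_0,\dots,T_V$ have width and height in $[1,\Lambda]$.*

*Proof.* For veering edges $e,f$, write $e\preceq f$ if $R(e)$ and $R(f)$ have overlapping lifts to $\widetilde S$ of the form $I\times J$ and $I'\times J'$, in common coordinates, with $I'\subset I$ and $J\subset J'$. This relation is reflexive, transitive and $a$-invariant.

*Step 1. If an upward flip $T\to T'$ removes $e$, and $e\preceq f$ with $f\ne e$, then $e\preceq e'\preceq f$ for some $e'\in T'$.*

Let $[0,W]\times[0,H]$ be the maximal rectangle of the flip. Denote its singularities by
$$p_l=(0,y_l),\quad p_r=(W,y_r),\quad p_b=(x_b,0),\quad p_t=(x_t,H).$$
By symmetry assume $y_l<y_r$. The edges $p_lp_t$, $p_bp_t$, $p_bp_r$ lie in $T'$, and each is $\succeq e$.

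Write $R(f)=I'\times J'$. The lower endpoint of $f$ is $p_l$ or has ordinate at most $0$. The upper endpoint is $p_r$ or has ordinate at least $H$. The closed rectangle $R(f)$ contains no singularities except the endpoints of $f$. Since $f\ne e$, there are three cases.

- The lower endpoint is $p_l$. Then $J'\supset[y_l,H]$ and $I'\subset[0,x_t]$, so $p_lp_t\preceq f$.
- The upper endpoint is $p_r$. Then symmetrically $p_bp_r\preceq f$.
- $J'\supset[0,H]$. Then neither $x_b$ nor $x_t$ is interior to $I'$. So $I'$ lies in the horizontal range of one of the three edges, and that edge is $\preceq f$.

*Step 2. With $k_0=(\nu(a)+1)N$, we have $e\preceq a^{k_0}e'$ for all $e,e'\in T_0$.*

Form a directed graph on the $N$ edges of $T_0$, with an arrow $e\to e'$ when $e\preceq ae'$. For $n\ge1$, there is a walk of length $n$ from $e$ to $e'$ if and only if $e\preceq a^ne'$. One direction is transitivity. For the other, apply Step 1 successively along $T_0,\dots,T_{nV}$ with $f=a^ne'$. None of these flips removes $f$, because a removed edge never returns.

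The vertical foliation is minimal, so long vertical segments are uniformly dense. As $R(a^ne')$ becomes arbitrarily tall and thin, $e\preceq a^ne'$ for all large $n$. Thus the graph is primitive.

Let $\nu=\nu(a)$. The fixed point in the definition of $\nu$ lies in $R(e)$ for some $e\in T_0$. A lift of $a^\nu$ fixing a lift of this point and its half-leaves shows that $e\preceq a^\nu e$. So the graph has a closed walk of length $\nu$.

From any vertex we can reach a vertex of this closed walk in exactly $N$ steps. The $\nu$-th power of the graph is strongly connected and has a loop at that vertex. So from there we can reach any vertex in exactly $\nu N$ further steps.

*Step 3.* Put $L=\lambda^{k_0+1}$ and $k=3(k_0+1)+60|\chi(S)|$. Then $k\le120\kappa(a)$. Penner's bound $\log\lambda\ge\log2/(6|\chi(S)|)$ from [P2] gives $\Lambda\ge1024L^3$.

By Step 2, any two widths in $T_0$ have ratio at most $\lambda^{k_0}$, and so do any two heights. Normalize so that the least height in $T_0$ and the least width in $T_V=aT_0$ are both $1$. Flips decrease widths and increase heights. So all widths and heights in $T_0,\dots,T_V$ lie in $[1,L]$. This proves part 3. Since $a$ preserves the product $wh$, it also proves part 1 for veering edges.

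For a general saddle connection $\sigma$, grow a rectangle whose diagonal is an initial piece of $\sigma$ until it meets a second singularity. This produces a veering edge no wider and no taller than $\sigma$, and part 1 follows.

For part 2, apply a power of $a$ so that $2L<W\le2\lambda L$. Then $H>2\lambda^{k_0}L$. The midpoint of the horizontal segment lies in some $R(e)$ with $e\in T_0$, so the segment crosses $R(e)$ from left to right. Likewise, the vertical segment crosses some $R(a^{k_0}e')$, with $e'\in T_0$, from bottom to top. The two segments meet by Step 2. ∎

Fix this normalization. A *rescaling* is a change of coordinates $(x,y)\mapsto(tx,y/t)$. Rescalings preserve parts 1 and 2 of Lemma 3.1, all products of a width and a height, and all ratios of steepnesses. For saddle connections and curves, put
$$\rho=\log_\Lambda s.$$
The map $a$ increases $\rho$ by $2/k$.

**Lemma 3.2.**

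1. *In any rescaling, a segment $u$ with $w(u)\ge\Lambda$ and $s(u)\le\Lambda^{-3}$ crosses every segment $v$ with $h(v)\ge\Lambda$ and $s(v)\ge\Lambda^3$.*
2. *Saddle connections $\sigma,\sigma'$ with $\rho(\sigma')\ge\rho(\sigma)+6$ cross at least $\max\{3,\Lambda^{-3}w(\sigma)h(\sigma')\}$ times.*

*Proof.* For part 1, shorten $v$ so that $h(v)=\Lambda$. Then $w(v)\le\Lambda^{-2}$. We claim that at most one point of $v$ is joined to a singularity by a horizontal segment of length at most $\Lambda^{-2}$.

Suppose there were two such points, and lift to $\widetilde S$. The two singularities are distinct, since $v$ minimizes vertical variation. They are joined by a path of horizontal variation at most $3\Lambda^{-2}$ and vertical variation at most $\Lambda$. The geodesic between them therefore contains a saddle connection with $wh\le3/\Lambda<1$. This contradicts Lemma 3.1.

Hence one of the two end thirds of $v$ runs from bottom to top in a rectangle of height $\Lambda/3$ and width $\Lambda^{-2}$. Symmetrically, a piece of $u$ runs from left to right in a rectangle of width $\Lambda/3$ and height $\Lambda^{-2}$. Take the vertical segment of length $\sqrt\Lambda$ centred in the first rectangle, and the horizontal segment of that length centred in the second. They meet by Lemma 3.1. So the rectangles pass completely across one another, and $u$ crosses $v$.

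For part 2, rescale so that $s(\sigma)\le\Lambda^{-3}$ and $s(\sigma')\ge\Lambda^3$. Then $w(\sigma),h(\sigma')\ge\Lambda^{3/2}$ by Lemma 3.1. Cutting into pieces and applying part 1 gives at least $\lfloor w(\sigma)/\Lambda\rfloor\lfloor h(\sigma')/\Lambda\rfloor$ crossings. This exceeds both stated bounds. ∎

In particular, $\rho$ varies by less than $6$ over the edges of a section. It also varies by less than $6$ over the saddle connections of a geodesic $\gamma^*$. So each of these saddle connections has $\rho$-value within $6$ of $\rho(\gamma)$.

**Lemma 3.3.** *For curves $\alpha,\beta$, put $I(\alpha,\beta)=i(\alpha,\beta)/(w(\alpha)w(\beta))$. Then*
$$I(\alpha,\beta)\le\Lambda^2\max\{s(\alpha),s(\beta)\}. \tag{2}$$
*If $\rho(\beta)\ge\rho(\alpha)+18$, then $i(\alpha,\beta)\ge3$ and*
$$I(\alpha,\beta)\ge\Lambda^{-3}s(\beta). \tag{3}$$

*Proof.* For the lower bounds, sum Lemma 3.2(2) over all pairs of saddle connections of $\alpha^*$ and $\beta^*$.

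For (2), work in any rescaling and write $|\cdot|$ for flat length. All saddle connections have length greater than $1$. So the cones of radius $1/2$ about the singularities are embedded and disjoint. There is also no cylinder of circumference at most $1$, since its boundary would contain a short saddle connection. Thus every ball of radius $1/20$ lies in one of these cones or is an embedded flat disc. All cone angles are at least $\pi$, so two segments of length at most $1/20$ cross at most twice.

Cut $\alpha^*$ and $\beta^*$ into at most $21|\alpha|$ and $21|\beta|$ such segments. The geodesics pass through singularities at most $|\alpha|$ and $|\beta|$ times. Each pair of passages contributes at most two intersections in (F2), as they are simple arcs in a disc with at most one puncture. Therefore
$$i(\alpha,\beta)\le(2\cdot21^2+2)|\alpha||\beta|\le\Lambda|\alpha||\beta|.$$
Choose the rescaling in which $w(\alpha)w(\beta)=h(\alpha)h(\beta)$. Then $|\alpha||\beta|\le2\bigl(w(\alpha)h(\beta)+h(\alpha)w(\beta)\bigr)$, and (2) follows. ∎

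Adjacent vertices of $\mathcal C(S)$ intersect at most twice. Hence
$$|\rho(\alpha)-\rho(\beta)|\le18\,d(\alpha,\beta),\qquad\text{and so}\qquad \ell(a)\ge\frac1{9k}. \tag{4}$$
The second inequality recovers the order of the lower bound of Gadre and Tsai [GT].

Now let $b$ be conjugate to $a$ or $a^{-1}$, and use primes for the objects associated to $b$. The structure $q'$ satisfies the lemmas above with the same $k$ and $\Lambda$.

**Lemma 3.4.** *Let $x_0,x_1,x_2$ be curves along which both $\rho$ and $\rho'$ increase by at least $21$ at each step. Let $y$ be a curve.*

- *If $\rho'(y)\ge\rho'(x_2)$, then $\rho(y)>\rho(x_1)-21$.*
- *If $\rho'(y)\le\rho'(x_0)$, then $\rho(y)<\rho(x_1)+21$.*

*Proof.* Exchanging horizontal and vertical exchanges the two assertions, so we prove the first. The cross-ratio
$$X=\frac{i(x_0,x_2)\,i(x_1,y)}{i(x_1,x_2)\,i(x_0,y)}$$
is unchanged if $i$ is replaced by $I$ or by $I'$. Applying (2) and (3) in $q'$ gives
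$$X\le\frac{\Lambda^2s'(x_2)\cdot\Lambda^2s'(y)}{\Lambda^{-3}s'(x_2)\cdot\Lambda^{-3}s'(y)}=\Lambda^{10}.$$
If $\rho(y)\le\rho(x_1)-21$, applying them in $q$ gives
$$X\ge\frac{\Lambda^{-3}s(x_2)\cdot\Lambda^{-3}s(x_1)}{\Lambda^2s(x_2)\cdot\Lambda^{2-21}s(x_1)}=\Lambda^{11},$$
a contradiction. ∎

## 4. Axes that fellow travel

Consider two intersecting curves in minimal position. Call a complementary region *plain* if it is an unpunctured disc with four corners, and *special* otherwise. The number of special regions depends only on the isotopy classes of the curves.

If a disc with convex corners, bounded by arcs of the two curves, is a union of plain regions, then it has exactly four corners. To see this, make each region a unit square and apply Gauss–Bonnet.

**Lemma 4.1.** *Let $T$ be a section of $q$. Let $\alpha,\beta$ be curves with*
$$\rho(\alpha)+13\le\rho(e)\le\rho(\beta)-13\qquad\text{for every edge }e\in T.$$
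*Suppose that $\alpha\cup\beta$ has at most $|\Sigma|$ special regions. Then $\tau^+(T)$ carries $\beta$, with weight at least $\Lambda^{-3}w(e)h(\beta)$ at each edge $e$. Likewise, $\tau^-(T)$ carries $\alpha$, with weight at least $\Lambda^{-3}h(e)w(\alpha)$ at $e$.*

*Proof.* Rescale so that some edge of $T$ has steepness $1$. The saddle connections of $\beta^*$ then have steepness at least $\Lambda^7$, and those of $\alpha^*$ at most $\Lambda^{-7}$. Lemma 3.2(1), applied after a further rescaling with $t=\Lambda^2$, shows that $\beta^*$ crosses every horizontal segment of length $1/\Lambda$. Similarly, $\alpha^*$ crosses every vertical segment of that length.

Let $p\in\Sigma$ have cone angle $m\pi$. On each horizontal ray at $p$, choose a crossing with $\beta^*$ at distance between $1/10$ and $1/5$ from $p$. Do the same for the vertical rays and $\alpha^*$. The strands through these points bound a polygon $P_p$ around $p$, inside the cone of radius $1/2$. It has $2m$ convex corners, and its sides alternate between $\alpha^*$ and $\beta^*$. The polygons $P_p$ are pairwise disjoint.

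Take representatives of $\alpha,\beta$ as in (F2), and move the polygons slightly so that their sides lie on these representatives. Each $P_p$ contains a puncture or has at least six corners. So it contains a special region. By hypothesis, it contains exactly one.

An arc of $\beta$ crossing $P_p$ cuts it into two polygons. The one missing the special region is a union of plain regions, so it is an unpunctured quadrilateral. Thus the arc is parallel to a $\beta$-side of $P_p$. If $p$ is not a puncture, we may isotope the curves inside $P_p$ so that $p$ lies in the special region. All these quadrilaterals then miss $p$.

Consequently, each passage of $\beta^*$ through $p$ enters near one vertical ray and leaves near a consecutive one, and $\beta$ goes around $p$ through the sector between those rays. (For $m=1$, this means one full turn around the puncture.) So at this passage $\beta$ crosses the same edges of $T$ as a vertical leaf passing close to $p$.

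Each saddle connection of $\beta^*$ is steeper than every edge of $T$. It therefore starts and ends in corners containing vertical rays, and it meets the widest side of every triangle it traverses.

Together these observations show that $\beta$, in normal position with respect to $T$, follows $\tau^+(T)$. Its weight at $e$ is at least the number of crossings of $\beta^*$ with $e$. By Lemma 3.2(2), this is at least $\Lambda^{-3}w(e)h(\beta)$. The argument for $\alpha$ is symmetric. ∎

**Proposition 4.2.** *Let $b$ be conjugate to $a$ or $a^{-1}$, and let $r\ge1$ be an integer. Suppose that some curve $x$ satisfies*
$$d(a^jx,b^jx)\le r\qquad\text{for all }|j|\le52rk.$$
*Then $a^j=b^j$ for some $j\ge1$.*

*Proof. Step 1: the ends of the orbits of $b$.* Put $x_i=a^{ik}x$. For $|i|\le52r$, inequality (4) for $q'$ gives
$$\rho(x_i)=\rho(x)+2i,\qquad |\rho'(x_i)-\rho'(x)-2i|\le18r.$$
So Lemma 3.4 applies to the triples $(x_{i-30r},x_i,x_{i+30r})$ with $i=\pm22$. Hence, for every curve $c$ and all large $j$,
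$$\rho(b^{-j}c)<\rho(x)-23,\qquad \rho(b^jc)>\rho(x)+23. \tag{5}$$

*Step 2: a section $T$ of $q$ is good if it has an edge $e$ with $|\rho(e)-\rho(x)|\le4$.*

All edges of $T$ have $\rho$-value within $10$ of $\rho(x)$. Let $c$ be the core curve of a flat cylinder of $q'$. Such a cylinder exists by [Ms]. Put $\alpha_j=b^{-j}c$ and $\beta_j=b^jc$, with $j$ large.

These are intersecting nonsingular closed geodesics of $q'$, each of constant direction. By Gauss–Bonnet they form no unpunctured bigon, and every complementary region containing no singularity of $q'$ is a parallelogram. So they have at most $|\Sigma'|=|\Sigma|$ special regions. By (5), Lemma 4.1 applies to $T,\alpha_j,\beta_j$.

The weighted curves $\lambda^{-j}\beta_j$ converge to a positive multiple of $\mu^+$. The function $w+h$ is positive on nonzero measured foliations, and $h/w$ is bounded below along this sequence by (5). So $h(\mu^+)>0$. Passing to the limit in Lemma 4.1 shows that $\tau^+(T)$ carries $\mu^+$ with all weights positive. Symmetrically, $\tau^-(T)$ carries $\mu^-$ with all weights positive.

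*Step 3: entire levels agree.* Let $\mathcal S_v,\mathcal S'_v\subset\mathcal X$ be the sets of sections of level $v$ for $q$ and $q'$. By Lemma 3.1(3),
$$|\rho(e)-2j/k|\le1\qquad\text{if } e\in T_v \text{ and } jV\le v\le(j+1)V. \tag{6}$$
By (6) and (V2), only finitely many veering edges have $\rho$-value in a given bounded interval. Every member of $\mathcal S_v$ shares an edge with $T_v$, by Lemma 2.1. So $\mathcal S_v$ is finite.

Choose an integer $j_0$ with $|2j_0/k-\rho(x)|\le1$. Put $v_0=j_0V$ and $J=\{v_0,\dots,v_0+kV\}$. By (6), every edge of every $T_v$ with $v\in J$ has $\rho$-value within $4$ of $\rho(x)$. In particular these $T_v$ are good.

If $v\in J$ and $T\in\mathcal S_v$, then $T$ shares an edge with $T_v$. By (V3) and Step 2, $T$ is joined to $T_v$ by flips through good sections. So $T$ is also joined to $T_{v_0}$ in this way. By Lemma 2.3, after adding a constant to the level function of $q'$,
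$$\mathcal S_v\subset\mathcal S'_v\qquad(v\in J).$$

Since $b$ is conjugate to $a^{\pm1}$, we have $V'=V$. For the same reason, the number of $\langle b\rangle$-orbits of sections of $q'$ equals the number of $\langle a\rangle$-orbits of sections of $q$. (Inversion rotates the flat structure by a right angle, which keeps the same veering edges.) These numbers are the sums of $|\mathcal S'_v|$ and of $|\mathcal S_v|$ over any $V$ consecutive levels. Hence $\mathcal S_v=\mathcal S'_v$ for all $v\in J$.

*Step 4: a finite subgroup.* For $0\le j\le k$ we now have
$$a^j\mathcal S_{v_0}=\mathcal S_{v_0+jV}=\mathcal S'_{v_0+jV}=b^j\mathcal S_{v_0}.$$
So the elements $a^{-j}b^j$ lie in the stabilizer of the nonempty finite set $\mathcal S_{v_0}\subset\mathcal X$. This stabilizer is a finite subgroup of $\mathrm{Mod}(S)$. By Nielsen realization [Ke] and the Hurwitz bound, its order is at most $42|\chi(S)|<k+1$. Therefore $a^{-i}b^i=a^{-j}b^j$ for some $i<j$, which gives $a^{j-i}=b^{j-i}$. ∎

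From now on, $O(\cdot)$ involves only absolute constants. Curve graphs are $\delta$-hyperbolic for an absolute $\delta$ [HPW], and pseudo-Anosov classes have axes [Bo]. Both facts are classical for the Farey graph. We use the following standard consequences of hyperbolicity, for geodesic lines $A$ and $B$.

**(H1)** The projection $\pi_A$ increases distances by at most $O(1)$. It maps the ball of radius $d(y,A)$ about $y$ to a set of diameter $O(1)$.

**(H2)** If $d(\pi_Ay,\pi_Az)$ exceeds a certain absolute constant, every geodesic from $y$ to $z$ passes within $O(1)$ of each point of $A$ between $\pi_Ay$ and $\pi_Az$. Thus $\operatorname{diam}\pi_A(B)$ is, up to $O(1)$, the length for which $A$ and $B$ fellow travel at distance $O(1)$.

**(H3)** If $A$ is an axis of $a$, parametrized towards the attracting point, then for all $j,t,y$,
$$d\bigl(a^jA(t),A(t+j\ell(a))\bigr)=O(1),\qquad d\bigl(\pi_A(a^jy),a^j\pi_A(y)\bigr)=O(1).$$

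**Proof of Theorem D.** Suppose that $\operatorname{diam}\pi_A(fA)>D$. By (H2), $A$ and $fA$ fellow travel for length $D-O(1)$. Choose $b=fa^{\pm1}f^{-1}$ translating in the same direction as $a$ along this stretch. Let $x$ be a vertex of $A$ nearest to the middle of the stretch.

By (H3), there is an absolute integer $r\ge1$ such that $d(a^jx,b^jx)\le r$ whenever $|j|\ell(a)\le D/2-O(1)$. So if $D\ge104rk\,\ell(a)+O(1)$, Proposition 4.2 gives $a^j=fa^{\pm j}f^{-1}$ for some $j\ge1$. This forces $f\in E(a)$.

Hence $\operatorname{diam}\pi_A(fA)\le104rk\,\ell(a)+O(1)$ for $f\notin E(a)$. The theorem follows, since $k\ell(a)\ge1/9$ by (4) and $k\le120\kappa(a)$. ∎

## 5. Free products

Given Theorem D, the argument is a standard one; compare [F] and [AD]. We give it in full to show that the constants are absolute.

**Proof of Theorem B.** Assume $b\ne1$. Let $A$ be an axis of $a$, and let $D=O(\kappa(a)\ell(a))$ be the bound in Theorem D.

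There is a nonempty $b$-invariant set of vertices $Y$ with
$$\operatorname{diam}\pi_A(Y)\le D+\ell(b)+O(1).$$
If $b$ is not pseudo-Anosov, it has bounded orbits, and hence an orbit $Y$ of diameter $O(1)$. If $b$ is pseudo-Anosov with axis $B$, let $Y$ be the vertex set of $\bigcup_m b^mB$, which lies within $O(1)$ of $B$. If $A$ and $B$ fellow travel for length $t$, then $A$ and $bA$ fellow travel for length $t-\ell(b)-O(1)$. Since $b\notin E(a)$, the bound follows.

Choose a vertex $o=A(0)$ of $A$ closest to $Y$. For each $m$ there is $y\in Y$ with $d(b^mo,y)=d(o,Y)\le d(y,A)$. By (H1), $\pi_A(b^mo)$ lies within $O(1)$ of $\pi_A(Y)$. This includes the case $m=0$. Applying Theorem D to the nontrivial powers of $b$, we obtain
$$K=O\bigl(\kappa(a)\ell(a)+\ell(b)\bigr)$$
such that $\pi_A(b^mA)$ lies within $K$ of $o$ whenever $b^m\ne1$. By (4), we may enlarge $K$ so that it dominates all absolute error terms below. Choose $C$ so that the hypothesis gives $|n|\ell(a)\ge30K$.

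Call $u=a^jb^m$ a *block* if $j$ is a nonzero multiple of $n$. The projections of $a^{-j}o$ and $b^mo$ lie within $K$ of $A(-j\ell(a))$ and $o$ respectively. By (H2), a geodesic between these two points passes within $3K$ of $o$. Hence
$$d(o,uo)=d(a^{-j}o,b^mo)\ge|j|\ell(a)+|m|\ell(b)-6K. \tag{7}$$

Suppose that $b^m\ne1$, and let $u'=a^{j'}b^{m'}$ be another block. The point $u^{-1}o$ is within $O(1)$ of $b^{-m}A$, so it projects within $2K$ of $o$. The point $u'o$ projects within $2K$ of $A(j'\ell(a))$. By (H2), the Gromov product satisfies
$$(u^{-1}o\mid u'o)_o\le3K. \tag{8}$$

Now let $u_i=a^{j_i}b^{m_i}$, $1\le i\le t$, be blocks with $b^{m_i}\ne1$ for $i<t$. Put $z_0=o$ and $z_i=u_1\cdots u_io$. By (7), consecutive points are at least $24K$ apart. By (8), $(z_{i-1}\mid z_{i+1})_{z_i}\le3K$. Induction with the four-point inequality gives $(z_0\mid z_{i+1})_{z_i}\le3K+O(\delta)\le4K$. Therefore
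$$d(o,u_1\cdots u_to)\ge\sum_{i=1}^t\bigl(d(o,u_io)-8K\bigr)\ge\sum_{i=1}^t\Bigl(\tfrac12|j_i|\ell(a)+|m_i|\ell(b)\Bigr). \tag{9}$$

Take an element of the abstract free product $\langle a^n\rangle*\langle b\rangle$ which is not conjugate into $\langle b\rangle$. It is conjugate either to a nontrivial power of $a^n$, or to a product of blocks with every $b^{m_i}\ne1$. Applying (9) to its powers shows that its image has positive translation length, and so is pseudo-Anosov. In particular, the free product embeds.

If $b$ is pseudo-Anosov, then $\ell(b)>0$, and (9) is a linear lower bound in the word length. A word beginning with a power of $b$ becomes a product of blocks after multiplication on the left by $a^n$. So the orbit map to $\mathcal C(S)$ is a quasi-isometric embedding. This is equivalent to convex cocompactness [KL, H]. ∎

**Proof of the upper bound in Theorem A.** Name the two elements so that $\ell(b)\le\ell(a)$. By Theorem B, $\langle a^n,b\rangle$ is free of rank two and convex cocompact once $|n|\ge C(6\chi(S)^2+1)$. For every $m\ne0$, the subgroup $\langle a^n,b^m\rangle$ is free of rank two and undistorted in it, hence also convex cocompact. ∎

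## 6. The lower bound

We use Penner's rotationally symmetric examples [P2]. Their slow motion in the curve graph was observed by Gadre and Tsai [GT].

Let $g\ge40$. Arrange the handles of $S_g$ symmetrically under a rotation $\theta$ of order $g$. For $i\in\mathbb Z/g$, let $\alpha_i$ and $\beta_i$ be the meridian and longitude of the $i$-th handle, and let $\gamma_i$ join handles $i-1$ and $i$. These curves fill $S_g$, and $\theta$ raises indices by one. The curve $\beta_i$ meets each of $\alpha_i,\gamma_i,\gamma_{i+1}$ once, and there are no other intersections.

Writing $D_c$ for the Dehn twist about $c$, put
$$\phi_i=D_{\alpha_i}D_{\gamma_i}D_{\beta_i}^{-1},\qquad a=\theta^{-1}\phi_0.$$
Then $a^n=\theta^{-n}\phi_{n-1}\cdots\phi_0$. By Penner's construction [P1], $a^g$ is pseudo-Anosov, and so is $a$.

Let $F_j$ be the union of the curves with indices $-j,\dots,j$. Say that a curve is *supported on* a union of curves if it lies in a regular neighbourhood of that union. Suppose that $2j+4\le g$, and apply $\phi_0,\dots,\phi_{g-1}$ in turn to a curve supported on $F_j$.

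- The maps $\phi_0,\dots,\phi_j$ keep it supported on $F_j$.
- After $\phi_{j+1}$ it is supported on $F_j\cup\gamma_{j+1}$. This is because $\beta_{j+1}$ misses $F_j$, and $\alpha_{j+1}$ misses $F_j\cup\gamma_{j+1}$.
- The maps $\phi_{j+2},\dots,\phi_{g-j-2}$ do nothing, because their twist curves miss $F_j\cup\gamma_{j+1}$.
- The remaining maps twist about curves of $F_{j+1}$.

Thus the curve is supported on $F_{j+1}$ at every stage.

Put $t=\lfloor g/20\rfloor$, $u=\lfloor g/3\rfloor$ and $n=tg+u\ge g^2/40$. The curves
$$c_0=\alpha_0,\qquad c_1=a^n\alpha_0,\qquad c_2=a^{2n}\alpha_0$$
are supported on $F_0$, $\theta^{-u}F_{t+1}$ and $\theta^{-2u}F_{2t+1}$ respectively. Since $u\ge3t+4$, these sets are pairwise disjoint. The curves $c_i$ are distinct because $a$ is pseudo-Anosov.

Let $b=D_{c_0}aD_{c_0}^{-1}$. It is independent of $a$, since $E(a)$ contains no Dehn twist. The group $\langle a^n,b^n\rangle$ contains
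$$b^na^{-n}=D_{c_0}D_{c_1}^{-1}\qquad\text{and}\qquad a^n(b^na^{-n})a^{-n}=D_{c_1}D_{c_2}^{-1}.$$
These generate $\mathbb Z^2$. This completes the proof of Theorem A. ∎

## 7. Pure mapping classes

A *pure* mapping class is a product of classes supported on disjoint connected essential subsurfaces, called its *domains*. Each factor is pseudo-Anosov on a nonannular domain, or is a nonzero power of a Dehn twist on an annular domain. We absorb twists about boundary curves of nonannular domains into the corresponding factors. Two subsurfaces *overlap* if, up to isotopy, they are neither disjoint nor nested.

Let $d_Y$ denote the subsurface projection distance of [MM2]. Let $Y$ be a domain of a pure class $a$, and let $c$ be a curve with nonempty projection to $Y$. There is an absolute $\varepsilon>0$ such that
$$d_Y(c,a^jc)\ge\varepsilon|j|/\chi(S)^2-O(1). \tag{10}$$
For nonannular $Y$, this is (4) applied to $Y$. For an annulus, it follows from the usual estimate for Dehn twists [MM2].

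We also use Behrstock's inequality with Leininger's uniform constant [M2, Lemma 2.13]. There is an absolute $B_0\ge10$ such that, if $Y,Z$ overlap and $c$ projects nontrivially to both, then
$$\min\{d_Y(c,\partial Z),\,d_Z(c,\partial Y)\}<B_0.$$

**Proof of Theorem C.** *Case 1: a domain $Y$ of $a$ overlaps a domain $Z$ of $b$.* Here we use Mangahas's ping-pong argument [M1]. Among curves for which the relevant projection is nonempty, put
$$X_a=\{c:d_Y(c,\partial Z)\ge B_0\},\qquad X_b=\{c:d_Z(c,\partial Y)\ge B_0\}.$$
Both sets are nonempty. A curve $c\in X_a$ must cross $\partial Z$, so it projects to $Z$, and $d_Z(c,\partial Y)<B_0$. In particular the two sets are disjoint.

By (10), $b^jX_a\subset X_b$ whenever $|j|\ge C\chi(S)^2$. Symmetrically, $a^jX_b\subset X_a$ for such $j$. So $a^n$ and $b^m$ freely generate a free group.

*Case 2: no domain of $a$ overlaps a domain of $b$.* The maximal members $W_1,\dots,W_t$ of the combined collection of domains are pairwise disjoint. We can write $a=\prod a_i$ and $b=\prod b_i$, with $a_i,b_i$ supported on $W_i$.

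If $W_i$ is an annulus, then $a_i$ and $b_i$ commute. Otherwise, let $\bar a_i,\bar b_i$ be their images in $\mathrm{Mod}(W_i)$, with boundary components treated as punctures. At least one of these images is pseudo-Anosov.

Suppose that $\bar a_i,\bar b_i$ are not independent. Centralizers of pseudo-Anosov classes are virtually cyclic, so suitable positive powers of $\bar a_i$ and $\bar b_i$ lie in one cyclic group. Boundary twists are central among classes supported on $W_i$. So the same powers of $a_i$ and $b_i$ commute.

If this happened for every nonannular $W_i$, then some positive powers of $a$ and $b$ would commute. Hence $\bar a_i,\bar b_i$ are independent for some $i$. Apply Theorem B on $W_i$, raising to a power the element with the larger translation length. Since $|\chi(W_i)|\le|\chi(S)|$, the elements $\bar a_i^{\,n},\bar b_i^{\,m}$ freely generate a free group. They are the images of $a^n,b^m$ under the restriction homomorphism $\langle a,b\rangle\to\mathrm{Mod}(W_i)$. So $a^n,b^m$ also freely generate a free group.

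For the last assertion, take a finite-index normal subgroup $\Gamma$ consisting of pure classes [I]. Roots are unique in $\Gamma$ [BP]. Therefore two elements of $\Gamma$ commute if some nonzero powers of them commute. So any two elements of $\Gamma$ either commute or are independent, and we may take
$$N=[\mathrm{Mod}(S):\Gamma]\cdot\lceil C\chi(S)^2\rceil.\qquad ∎$$

**Remark.** Purity cannot be dropped from the first assertion of Theorem C. Let $a$ exchange two disjoint nonannular subsurfaces $Y,Y'$, with $a^2$ pseudo-Anosov on $Y$. Let $b$ be the Dehn twist about a nonperipheral curve in $Y$. Then $a$ and $b$ are independent. But for all odd $n$ and all $m\ne0$, the elements $b^m$ and $a^nb^ma^{-n}$ generate $\mathbb Z^2$. So Fujiwara's question has a positive answer for pure classes and a negative answer in general.
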